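\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\Q{\mathbb Q}
\newcommand\B{\mathbb B}
\newcommand\La{\Lambda}
\newcommand\cL{\mathcal L}
\newcommand\cI{\mathcal I}
\newcommand\cT{\mathcal T}
\newcommand\eps{\varepsilon}
\newcommand\bz{\mathbf z}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Mott's formula for the Anderson model in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Mott's formula for the zero temperature ac-conductivity of the Anderson model on $\Z^d$, as an asymptotic equality with an explicit constant, in every dimension. It holds at every Fermi energy in the region of complete localization at which the density of states is positive, for every compactly supported single-site density of bounded variation. The constant is determined by the density of states and by the norm that governs the decay of the Green's function. The main step is a renewal theorem for the logarithm of the Green's function on windows of bounded length, which excludes a log-periodic modulation of the conductivity.
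\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Localization for the Anderson model is established by the multiscale analysis \cite{FS,GK} or by the fractional moment method \cite{AM,ASFH}. The eigensystem multiscale analysis of Elgart and Klein \cite{EK} describes the outcome directly: in an energy interval, a typical box has well separated eigenvalues, and each eigenfunction decays exponentially away from a center. The response to a slowly oscillating electric field comes from the rare exceptions, namely pairs of states whose energies almost coincide.

Mott \cite{Mo} argued that at frequency $\nu$ the relevant pairs are those whose tunneling amplitude is of order $\nu$. He placed them in a shell of bounded thickness and radius of order $\log\frac1\nu$, and predicted a conductivity proportional to $\nu^2(\log\frac1\nu)^{d+1}$. Berezinskii \cite{Be} obtained this behavior diagrammatically for a weakly disordered line, and Kirsch, Lenoble and Pastur \cite{KLP} gave a systematic heuristic derivation. Klein, Lenoble and M\"uller \cite{KLM} defined the conductivity rigorously and proved the upper bound $C\nu^2(\log\frac1\nu)^{d+2}$. They identified the shell as the unjustified assumption in Mott's argument, and gave reasons to expect the power $d+2$.

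We show that Mott's prediction is exact. A version of our main result, Theorem~\ref{thmMott}, is the following.

\begin{theorem*}[Mott's formula]
Let $d\ge1$, and let the Fermi energy $E$ lie in the region of complete localization, with density of states $n(E)>0$. Then the average conductivity satisfies
\[
\lim_{\nu\downarrow0}\frac{\bar\sigma_E(\nu)}{\nu^2(\log\frac1\nu)^{d+1}}
=\frac{\pi(d+2)}{12}\,n(E)^2\int_{\{\gamma_E\le1\}}x_1^2\,dx ,
\]
where $\gamma_E$ is the norm for which the Green's function decays like $e^{-\gamma_E(x)}$.
\end{theorem*}

A reduction to two-level systems turns the problem into counting the sites $y$ at which $T(0,y)=-\log|G(0,y)|$ lies in a bounded window around $s=\log\frac1\nu$. The function $T$ behaves like a first passage time, and a geometric argument counts the sites in windows of length $h$ with relative error $O(h^{-\kappa})$. This gives the order of magnitude but not the limit. It leaves open that $T$ prefers an arithmetic progression, which would multiply the conductivity by a periodic function of $\log\nu$.

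Excluding this is the heart of the paper. On a line, $T$ is a sum of weakly dependent terms. For $d\ge2$ the Green's function is a signed sum over competing paths, and changing one path shifts $T$ only until a competitor takes over. We first show that competitors are scarce. For this we insert resonances in a hierarchical pattern, which multiplies a Green's function by $e^K$ at a cost in probability of only $\exp(K^{1-\zeta})$. The saving comes from the freedom to choose their positions, and it uses the polynomial growth of $\Z^d$. We then sharpen one existing resonance, hidden among many similar ones. This shifts $T$ by an arbitrarily large amount at bounded cost.

Several tools come from elsewhere. The two-level picture is Mott's. Resonances were used to influence distant Green's functions by Aizenman and Warzel \cite{AW}. Decay norms below the spectrum go back to Zerner \cite{Ze}, and our construction adapts the methods of Talagrand \cite{Ta} and Alexander \cite{Al} for first passage percolation. In that setting the size of the growing boundary was bounded for most times in \cite{DHL}. Lemma~\ref{lemKneser} is a variant of Kneser's inequality \cite{Kn}. The passage from overlap to invariance follows the Choquet--Deny argument \cite{CD}.

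The results are stated in Section~\ref{secmain}, and Section~\ref{secpre} contains the basic estimates. The norm is constructed in Section~\ref{secnorm}. Long windows are treated in Section~\ref{seclong}, and short windows in Sections~\ref{secamp} and~\ref{secshort}. Mott's formula is proven in Section~\ref{secMott}.

\section{Main results}\label{secmain}

We write $\|x\|$ for the sup norm, $\La_r(x)=\{y\in\Z^d;\ \|y-x\|\le r\}$ and $\La_r=\La_r(0)$. Sites are neighbors, $x\sim y$, if their Euclidean distance is one. Constants $c,C>0$ may change from line to line. Scales are rounded to integers when needed.

\begin{definition}
The Anderson model is $H=-\Delta+V$ on $\ell^2(\Z^d)$, where $(\Delta\varphi)(x)=\sum_{y\sim x}\varphi(y)$ and $V(x)=\omega_x$. The $\omega_x$ are independent, with a common density $\rho$ of compact support and bounded variation.
\end{definition}

The uniform distribution is an example. For finite $\Theta$ we let $H_\Theta$ be the restriction of $H$ and $G_\Theta=(H_\Theta-E)^{-1}$.

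\begin{definition}[\cite{KLM}]
An energy $E$ is in the region of complete localization if, for some open interval $I\ni E$ and some $q\in(0,1)$,
\[
\sup_{\lambda\in I,\ \eta\ne0}\E|\langle\delta_x,(H-\lambda-i\eta)^{-1}\delta_y\rangle|^q\le Ce^{-c\|x-y\|}.
\]
\end{definition}

This region contains the energies at which a multiscale analysis can be performed \cite{ASFH,GK}, and hence the intervals obtained in \cite{EK}. We fix such an $E$. After decreasing $I$ and $q$, we have \cite[Theorems 1.2 and 1.3]{ASFH}
\begin{equation}\label{loc}
\E|\langle\delta_0,(H_{\La_r}-\lambda)^{-1}\delta_y\rangle|^q\le Ce^{-cr}\quad\text{for }\|y\|=r,\ \lambda\in I.
\end{equation}
The spectrum in $I$ is almost surely pure point and simple \cite{Si}. The real normalized eigenpairs $(\phi_j,\lambda_j)$ with $\lambda_j\in I$ satisfy \cite[Appendix A]{ASFH}
\begin{equation}\label{corr}
\E\,\mathsf Q(x,y)\le Ce^{-c\|x-y\|},\quad\text{where }\mathsf Q(x,y)=\sum_j|\phi_j(x)\phi_j(y)|\le1.
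\end{equation}
The density of states $n$ is continuous on $I$ (Lemma~\ref{lemself}). If $\rho$ is bounded below on its support and the support is an interval, then $n>0$ in the interior of the spectrum \cite{We,HM}.

Let $\Sigma_E$ be the conductivity measure of \cite[Section 3]{KLM}, and let $\bar\sigma_E(\nu)=\nu^{-1}\Sigma_E([0,\nu])$ be the average conductivity. In the eigenbasis, for small $\nu$, its definition is the Kubo formula
\begin{equation}\label{kubo}
\Sigma_E([0,\nu])=\pi\,\E\sum_{\lambda_j\le E<\lambda_k\le\lambda_j+\nu}\phi_j(0)^2\,(\lambda_k-\lambda_j)\langle\phi_j,X_1\phi_k\rangle^2 .
\end{equation}
Here $X_1$ is multiplication by $x_1$, and the factor $\phi_j(0)^2$ implements the trace per unit volume.

Proposition~\ref{propnorm} provides a nonrandom norm $\gamma=\gamma_E$ on $\R^d$ such that $-\log|G_\Theta(0,y)|=\gamma(y)+o(\|y\|)$ in probability for large boxes $\Theta$. Let $\B=\{\gamma\le1\}$.

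\begin{theorem}\label{thmMott}
Let $E$ be in the region of complete localization, with $n(E)>0$. Then
\[
\bar\sigma_E(\nu)=\Big(\frac{\pi(d+2)}{12}\,n(E)^2\int_\B x_1^2\,dx+o(1)\Big)\,\nu^2\Big(\log\frac1\nu\Big)^{d+1}\quad\text{as }\nu\downarrow0.
\]
\end{theorem}

By subtraction, on every window $[a\nu,b\nu]$ with fixed $0\le a<b$, the measure $\Sigma_E$ is asymptotic to the one with density $\frac{\pi(d+2)}4n(E)^2(\int_\B x_1^2)\,\nu^2(\log\frac1\nu)^{d+1}$. We make no claim about absolute continuity or about the rate of convergence.

The next theorem is the precise form of Mott's assumption about the shell.

\begin{theorem}\label{thmren}
Under the same hypotheses, for every fixed $h>0$,
\[
\lim_{s\to\infty}s^{1-d}\sum_y\P\big\{s<-\log|G_{\La_{s^4}}(0,y)|\le s+h\big\}=d\,|\B|\,h .
\]
\end{theorem}

\section{Preamble on Green's functions}\label{secpre}

\subsection{Notation and identities}
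We consider Green's functions $G=(H_\Theta+\Gamma-E)^{-1}$, where $\Theta$ is finite and $\Gamma$ is a nonrandom real symmetric matrix. We say that $G$ is \emph{free} in $S\subset\Theta$ if the rows of $\Gamma$ indexed by $S$ vanish. A \emph{source} is a nonrandom real vector, and a site $x$ is identified with $\delta_x$. We set $G(f,g)=\langle f,Gg\rangle$ and $T(f,g)=-\log|G(f,g)|$.

The symbols $\P_S$ and $\E_S$ average over $\{\omega_x\}_{x\in S}$ only. All bounds are uniform in $\Theta$, $\Gamma$, the sources, and almost all values of the other variables.

A superscript $(z)$ indicates that the site $z$ has been removed. We have
\begin{equation}\label{rank}
G(z,z)=\frac1{\omega_z-a_z},\qquad G(f,g)=G^{(z)}(f,g)+\frac{G(f,z)G(z,g)}{G(z,z)},
\end{equation}
where $a_z$ and $G(f,z)/G(z,z)$ do not depend on $\omega_z$. We write $a_z^r$ for the value of $a_z$ belonging to $G_{\La_r(z)}$.

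If $G$ is free in $S$, $f$ vanishes on $S$ and $y\in S$, then Green's identity for $Gf$ and $G\delta_y$ gives
\begin{equation}\label{green}
|G(f,y)|\le\sum|G(f,v)|\,|G(v',y)| .
\end{equation}
The sum is over ordered pairs $v\sim v'$ with exactly one member in $S$.

\subsection{Averaging over finitely many sites}

\begin{lemma}\label{lempoly}
Let $v_1,\dots,v_k$ be independent, where $v_i$ has a density at most $C/|I_i|$ supported in an interval $I_i$. If $P\ne0$ is affine in each variable, there is a number $\bar P>0$ with $|P|\le2^k\bar P$ and $\E(\bar P/|P|)^{1/2}\le C^k$.
\end{lemma}

\begin{proof}
Rescale each $I_i$ to $[0,1]$, and let $\bar P$ be the largest modulus of a coefficient. Use induction and $\int_0^1|av+b|^{-1/2}dv\le C\max(|a|,|b|)^{-1/2}$.
\end{proof}

By Cramer's rule, $G(f,g)$ is a quotient of two such polynomials. So for $T=T(f,g)<\infty$ and any $S$ there is $\bar T$, independent of the variables in $S$, with
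\begin{equation}\label{center}
\E_Se^{|T-\bar T|/(4|S|)}\le C .
\end{equation}
We call $\bar T$ the center of $T$ for $S$. If $h\ge8|S|$, then $\E_Se^{-|T-\sigma|/h}$ is comparable to $e^{-|\bar T-\sigma|/h}$. The Cauchy--Schwarz inequality then gives, for $Y\ge0$,
\begin{equation}\label{dec}
\E_S\big[Ye^{-|T-\sigma|/h}\big]\le C(\E_SY^2)^{1/2}\,\E_Se^{-|T-\sigma|/h}.
\end{equation}

\begin{lemma}\label{lembasic}
There is $\mu\in(0,\frac12]$ such that the following hold.
\begin{enumerate}
\item $\E_{\{x,y\}}|G(x,y)|^{1/2}\le C$ and $\P\{\|G\|>t\}\le C|\Theta|/t$.
\item $\P_{\{z\}}\{|a+G(f,g)|<\eps|G(f,z)G(z,g)|\}\le C\eps$ for every $a\in\R$.
\item If $G$ is free in $\La_2(x)$, and $y\sim x$ or $y=x$, then $\P_{\La_2(x)}\{|G(x,y)|<\eps\}\le C\eps^{1/2}$.
\item If $G$ is free in $\La_{r+1}(x)$, then for every site $y$
\[
\P_{\La_{r+1}(x)\cup\{y\}}\{|G(x,y)-G_{\La_r(x)}(x,y)|>e^{-\mu r}\}\le Ce^{-cr},
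\]
where $G_{\La_r(x)}(x,y)=0$ for $y\notin\La_r(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) consists of the a priori bound \cite{AM,ASFH} and Wegner's estimate \cite{We}.

(2) With $v=\omega_z-a_z$, \eqref{rank} shows that the quotient of $a+G(f,g)$ by $G(f,z)G(z,g)$ is $v(1+a'v)$, where $a'$ does not depend on $\omega_z$. Suppose its modulus is less than $\eps$. If $|1+a'v|\ge\frac12$, then $|v|\le2\eps$. Otherwise $|1+a'v|\le2\eps|a'|$. Both sets have measure at most $4\eps$.

(3) On $S=\La_2(x)$ we have $G=(V-E+K)^{-1}$ by Schur's formula. The matrix $K$ is real symmetric, and its columns at $x$ and $y$ are those of $-\Delta$. Write $G(x,y)=P/P_1$ with $P_1=\det(V-E+K)$. At the complex point $V^*=E+iM$, $M=4d$, the inverse $R$ satisfies $\|R\|\le1/M$ and
\[
R=(iM)^{-1}-(iM)^{-2}K+(iM)^{-2}KRK .
\]
Hence $|R(x,y)|\ge c$. Moreover $|P_1(V)/P_1(V^*)|=|\det(1+(V-V^*)R)|\le C$ for bounded $V$. Thus $\bar P_1\le C|P_1(V^*)|\le C|P(V^*)|\le C\bar P$, and Lemma~\ref{lempoly} applies.

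(4) The difference equals $\sum G_{\La_r(x)}(x,v)G(v',y)$, summed over the bonds leaving $\La_r(x)$. Use \eqref{loc} and (1).
\end{proof}

\begin{lemma}\label{lemself}
If $G$ is free in $\La_{r+1}(x)$ and $r\ge2$, then
\begin{gather}
\P_{\La_2(x)}\{|a_x-v|\le\eps\}+\E_{\La_2(x)}\sup_{|t|\le\eps}|\rho(a_x+t)-\rho(a_x)|\le C\eps^c\quad(v\in\R),\label{anti}\\
\P_{\La_{r+1}(x)}\{|a_x-a_x^r|>e^{-cr}\}+\E_{\La_{r+1}(x)}|\rho(a_x)-\rho(a_x^r)|\le Ce^{-cr}.\label{aloc}
\end{gather}
The density of states is continuous on $I$, and $n(E)=\lim_r\E\rho(a_0^r)$.
\end{lemma}

\begin{proof}
We have $a_x=E+G^{(x)}(f,f)$ with $f=\sum_{z\sim x}\delta_z$, and $G^{(x)}(f,z)=G(x,z)/G(x,x)$. Apply Lemma~\ref{lembasic}(2) to $G^{(x)}$ at a neighbor $z$, and bound this quotient below by (1) and (3). This bounds the first term in \eqref{anti}. The supremum in the second is at most the variation of $\rho$ on $[a_x-\eps,a_x+\eps]$, so Fubini's theorem bounds it as well. Since $a_x=\omega_x-1/G(x,x)$, \eqref{aloc} follows from Lemma~\ref{lembasic}(3), (4) and \eqref{anti}.

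These bounds are uniform in the energy $\lambda\in I$. By rank one perturbation theory, $\E\rho(a_0^r(\lambda))$ is the density of the averaged spectral measure of $H_{\La_r}$ at $\delta_0$. It is continuous by \eqref{anti} and converges uniformly by \eqref{aloc}.
\end{proof}

\subsection{Good configurations}
Let $G$ be free in $\La_{4R}(x)$ and let $f$ be a source. We say that the configuration is \emph{$b$-good} on $\La_R(x)$ if, for all sites $y,z$ of this box and for $g=f$ or $g$ a site of the box,
\begin{gather}
T(g,z)\le T(g,y)+T(y,z)+b,\tag{G1}\\
T(y,z)\ge\mu\|y-z\|-b,\qquad T(y,z)\le b\ \text{ if $y\sim z$ or $y=z$},\tag{G2}\\
|G(y,z)-G_{\La_r(y)}(y,z)|\le e^{-\mu r}\quad\text{for }b\le r\le2R.\tag{G3}
\end{gather}
By Lemma~\ref{lembasic}, this fails with $\P_{\La_{4R}(x)}$-probability at most $CR^Ce^{-cb}$. In a good configuration $|T(g,y)-T(g,z)|\le Cb\|y-z\|$. If two good configurations differ at a bounded number of sites of the box, the second order resolvent identity and (G1), (G2) give
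\begin{equation}\label{change}
|T'(g,y)-T(g,y)|\le Cb .
\end{equation}

\section{The decay norm}\label{secnorm}

\begin{proposition}\label{propnorm}
There are a norm $\gamma$ on $\R^d$ and $\alpha<1$ such that, whenever $G$ is free in $\La_{N^3}$,
\[
\P_{\La_{N^3}}\Big\{\max_{\|y\|\le N}|T(0,y)-\gamma(y)|>N^\alpha\Big\}\le Ce^{-N^c}.
\]
\end{proposition}

\begin{proof}
\emph{Chains.} Suppose weights $w(v,v')\ge\mu\ell/2$ are given for $\|v-v'\|=\ell$. Let $D(y)$ be the least total weight of a chain with such steps from $0$ to $\La_\ell(y)$. Assume that the configuration is $b$-good on $\La_{N^2}$ and that $|T-w|\le\delta$ there, where $\log N\le b\le\delta=o(\ell)$ and $\ell\le\sqrt N$. We claim that for $\|y\|\le N$
\begin{equation}\label{chain}
|T(0,y)-D(y)|\le Cb(\delta N/\ell+\ell).
\end{equation}
If $\|v-y\|>\ell$, then \eqref{green} with $S=\La_\ell(v)$ gives $v'$ with $\|v'-v\|=\ell$ and $T(v,v')+T(v',y)\le T(v,y)+Cb$. Each such step lowers $T(\cdot,y)$ by $c\ell$. Since $T(0,y)\le CbN$, we reach $\La_\ell(y)$ in $CbN/\ell$ steps. This bounds $D$ from above. An optimal chain then also has at most $CbN/\ell$ steps, and (G1) along it gives the other half of \eqref{chain}.

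\emph{Concentration.} Take $\ell=N^{1/(20d+20)}$ and $b=\delta=\ell^{1/10}$. Let $w(v,v')$ be $-\log|G_{\La_{\ell^2}(v)}(v,v')|$, truncated to $[\mu\ell/2,\ell^2]$. By (G3), \eqref{chain} applies.

For every $\omega$ an optimal chain is self-avoiding and has at most $CN$ steps. Let $\alpha_z(\omega)$ be $\ell^2$ times the number of its steps whose weight depends on $\omega_z$. Then
\[
D(\omega')\le D(\omega)+\sum_{z:\,\omega'_z\ne\omega_z}\alpha_z(\omega),\qquad\sum_z\alpha_z^2\le\varsigma^2:=CN\ell^{4d+4}.
\]
By Talagrand's convex distance inequality \cite[Theorem 4.1.1]{Ta}, such a function differs from its median by $t\varsigma$ with probability at most $4e^{-t^2/4}$. So there are $\alpha_0<1$ and nonrandom $m_N(y)$, independent of $\Theta$ and $\Gamma$, with $|T(0,y)-m_N(y)|\le N^{\alpha_0}$ on $\La_N$, except with probability $Ce^{-N^c}$.

\emph{Convergence.} Now let $\ell^2\le N\le\ell^4$. Apply \eqref{chain} with $w(v,v')=m_\ell(v'-v)$, $\delta=\ell^{\alpha_0}$, and $b$ a small power of $\ell$. Set
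\[
\gamma_\ell(y)=\min\Big\{\sum t_im_\ell(v_i);\ t_i\ge0,\ \|v_i\|=\ell,\ \sum t_iv_i=y\Big\}.
\]
This function is convex and homogeneous, with $\frac\mu2\|y\|\le\gamma_\ell(y)\le Cb\|y\|$. Some minimizer has at most $d$ nonzero $t_i$. Rounding them shows $|D-\gamma_\ell|\le Cb\ell$. Hence, for some $\alpha_1<1$, we have $|T(0,y)-\gamma_\ell(y)|\le N^{\alpha_1}$ on $\La_N$, except with probability $Ce^{-N^c}$.

Taking $N=\ell^4$ gives $|\gamma_\ell(y)-\gamma_{\ell'}(y)|\le C\ell^{-c}\|y\|$ for $\ell\le\ell'\le\ell^2$. So $\gamma_\ell$ converges at a polynomial rate to a limit $\gamma$. The limit is even, by reflection symmetry, and is therefore a norm.
\end{proof}

\section{Long windows}\label{seclong}

In this section $s$ is large, $G=G_{\La_{s^4}}$ and $T(y)=T(0,y)$. Let $[x]$ be the lattice point nearest to $x\in\R^d$. We set
\[
\cT_\sigma=\{x\in\R^d;\ T([x])\le\sigma\},\qquad p=d|\B|s^{d-1}.
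\]

\begin{proposition}\label{proplong}
There are $\beta\in(\frac12,1)$, $\kappa>0$ and $h_*$ such that, for $|\sigma-s|\le s^\beta$ and $h_*\le h\le s^\beta$,
\begin{gather}
\E|\cT_{\sigma+h}\setminus\cT_\sigma|=ph\,(1+O(h^{-\kappa})),\label{count}\\
\E\big|\cT_{\sigma+h}\,\triangle\,(1+\tfrac hs)\cT_\sigma\big|\le Cph^{1-\kappa}.\label{align}
\end{gather}
\end{proposition}

Summing \eqref{count} over windows gives, for $1\le h\le s^{1/4}$ and $|\sigma-s|\le s^\beta/2$,
\begin{equation}\label{window}
\sum_y\E e^{-|T(y)-\sigma|/h}\le Chs^{d-1}.
\end{equation}

\begin{lemma}\label{lemKneser}
Let $A\subset S\B$ be finite, and let $V(r)=|A+r\B|$. Then $V$ is absolutely continuous, and $r^{1-d}\{(S+r)V'(r)-dV(r)\}$ agrees almost everywhere with a nonnegative nonincreasing function.
\end{lemma}

\begin{proof}
Let $g(x)=\min_{a\in A}\gamma(x-a)$. Assign each $x$ to a minimizing $a$, breaking ties by a fixed order. By the triangle inequality the cell of $a$ is star-shaped about $a$. Let $R_a(\vartheta)$ be its radial function, for $\vartheta\in\partial\B$. In polar coordinates $dx=t^{d-1}dt\,m(d\vartheta)$,
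\[
V'(r)=r^{d-1}\sum_a\int1_{\{R_a>r\}}\,dm .
\]
Integrating the divergence of $x\,(r-g(x))_+$ gives $d\int_0^rV=\int_{\{g<r\}}x\cdot\nabla g$. At $x=a+t\vartheta$ in the cell of $a$, we have $x\cdot\nabla g=t+a\cdot\nabla\gamma(\vartheta)$ almost everywhere. Differentiating in $r$, we find that the function in question equals
\[
\sum_a\int1_{\{R_a>r\}}\,(S-a\cdot\nabla\gamma)\,dm .
\]
Finally, $a\cdot\nabla\gamma\le\gamma(a)\le S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proplong}]
Fix $\alpha<\alpha'<\beta^2$ with $\frac12<\beta<1$, and let $\eta=s^{\beta-1}\log s$. By Proposition~\ref{propnorm} and Lemma~\ref{lembasic}(4), except with probability $Ce^{-s^c}$,
\begin{equation}\label{global}
|T(y)-\gamma(y)|\le Cs^\alpha\quad\text{whenever }\min(T(y),\gamma(y))\le2s .
\end{equation}
We work on this event.

\emph{Comparison with parallel sets.} Let $H\le s^\beta$, $\delta=H^{\alpha'}$ and $|\sigma_0-s|\le\eta s$. Set $A=\{y;\ T(y)\le\sigma_0\}$ and $A_r=A+r\B$. Call a site $x$ typical if, for all $y,z\in\La_{CH}(x)$,
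\[
T(z)\le T(y)+T(y,z)+\tfrac\delta{10}\quad\text{and}\quad|T(y,z)-\gamma(y-z)|\le\tfrac\delta{10}.
\]
With $S=\La_{CH^3}(x)$, this fails with $\P_S$-probability at most $Ce^{-H^c}$.

Let $\delta\le r\le5H$. If $[x]$ is typical, then
\[
x\in A_{r-\delta}\ \Longrightarrow\ x\in\cT_{\sigma_0+r}\ \Longrightarrow\ x\in A_{r+\delta}.
\]
The first implication is immediate. The second is \eqref{green} for the $\gamma$-ball of radius $r+\delta/2$ about $[x]$.

If either implication fails at a site $x$, then $|T(x)-\sigma_0|\le5H+\max_y|T(x)-T(y)|$, with $y\in\La_{CH}(x)$. Each of these differences is bounded by a sum of $CH$ variables with exponential tails, by Lemma~\ref{lembasic}(2), (3). So \eqref{dec}, with $h_1=8|S|$, bounds the expected volume of the failures by
\begin{equation}\label{err}
Ce^{-H^c}\sum_x\E e^{-|T(x)-\sigma_0|/h_1}.
\end{equation}
Suppose windows of length $H$ within distance $s^\beta$ of $\sigma_0$ are known to have expected volume at most $2pH$. Then \eqref{err} is at most $Cp$. Indeed, we sum over windows if $h_1\le s^{\beta/2}$, and bound the sum by $Cs^{4d}$ otherwise.

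\emph{Induction on scales.} We show that $\E|\cT_{\sigma+H}\setminus\cT_\sigma|$ differs from $pH$ by at most $pH^{1-\kappa}$. For $s^{\beta^2}\le H\le s^\beta$ and $|\sigma-s|\le\eta s$ this follows from \eqref{global}, if $\kappa$ is small.

Assume it at scale $H$. Let $h=H^\beta$ and $\sigma_0=\sigma-3H$. By \eqref{global}, Lemma~\ref{lemKneser} applies to $A$ with $S=\sigma_0+Cs^\alpha$. It gives, for $H\le r'\le r\le5H$,
\[
\frac{d}{dr}\E|A_r|=p(1+O(\eta))+e(r),\qquad0\le e(r)\le Ce(r').
\]
Integrate over $[H+\delta,2H-\delta]$, and use the comparison and the induction hypothesis. We get $e(r)\le Cp(H^{-\kappa}+\eta+\delta/H)$ for $2H\le r\le5H$. A second use of the comparison yields
\[
\big|\E|\cT_{\sigma+h}\setminus\cT_\sigma|-ph\big|\le Cph\,(H^{-\kappa}+\eta+\delta/h)\le ph^{1-\kappa},
\]
for small $\kappa$ and $H\ge h_*$. Each step shrinks the admissible range of $\sigma$ by $Cs^\beta$, and any $h\ge h_*$ is reached in $O(\log\log s)$ steps. This proves \eqref{count}.

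For \eqref{align}, take $H=h$ and $\sigma_0=\sigma$. By \eqref{global}, $(1+\frac hs)\cT_\sigma\subset A_r$ with $r=h(1+C\eta)+C$. Up to expected volume $Cp$, this set lies in $\cT_{\sigma+r+\delta}$. By \eqref{count}, $\E|(1+\frac hs)\cT_\sigma\setminus\cT_{\sigma+h}|\le Cph^{1-\kappa}$, after decreasing $\kappa$. The expected volumes of the two sets agree to the same accuracy.
\end{proof}

\section{Amplification by resonances}\label{secamp}

\subsection{Setting}
Let $N$ be large, and set
\[
\cL=\log N,\qquad b=\cL\log\cL,\qquad h=(\log\cL)^{10},\qquad\La=\La_{5N^3}.
\]
\emph{Boundary data} consist of a matrix $\Gamma$ and a source $f$ supported on $\{\|x\|=5N^3\}$, such that $u=Gf$ has $u(0)\ne0$ almost surely. Here $G=(H_\La+\Gamma-E)^{-1}$. We write $L=\log|u(0)|$. A quantity is \emph{negligible} if it is $O(N^{-k})$ for every $k$.

Set $\hat a_z=a_z^{b^2}$, $\eps_z=\omega_z-\hat a_z$ and $\xi_z=-\log|\eps_z|$. By Lemma~\ref{lemself}, $a_0^r$ converges in probability to a variable $a$ without atoms, with $\E\rho(a)=n(E)>0$. Since $\rho$ has countably many discontinuities, there are an open interval $J_0$ with $\P\{a\in J_0\}>0$ and $c_0\in(0,1]$ such that $\rho\ge c_0$ within distance $c_0$ of $J_0$.

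We call $z$ \emph{tunable} if $\hat a_z\in J_0$. By \eqref{aloc} we can fix $r_0\ge3$ such that, with $B_z=\La_{r_0}(z)$, we have $\P_{B_z}\{z\text{ is tunable}\}\ge c$.

We call $z$ \emph{tame} if $|G_{\La_{b^2}(y)}(y,y')|\le b^{5d^2}$ for all $y,y'\in B_z$. This depends only on $\La_{2b^2}(z)$, and fails with $\P_{B_z}$-probability at most $Cb^{-5d^2/2}$.

From now on a configuration is \emph{good} if it is $b$-good on $\La_{N^3}$ and every self-avoiding path in that box with $m\ge b^{4d}$ sites has at least $m/2$ tame sites. The complement has negligible probability. Indeed, a violating path contains $j=cm/b^{2d}$ sites that are not tame and are mutually $4b^2$-separated. Listed along the path, they can be chosen in $N^C(Cm/j)^{dj}$ ways, and each choice has probability at most $(Cb^{-5d^2/2})^j$.

In a good configuration $|a_z-\hat a_z|\le e^{-cb^2}$, by (G2) and (G3).

For a source $g$ and a site $y$ let
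\[
J_z(g,y)=\max|G(g,z_1)|\,|G(z_2,y)|,
\]
where $z_1$ and $z_2$ range over $z$ and its neighbors. Consider an annulus of thickness $D\ge b^{5d}$ that separates $g$ from $y$. In a good configuration
\begin{equation}\label{surf}
\sum_{z\text{ tame, in the annulus}}\min\big(1,J_z(g,y)/|G(g,y)|\big)\ge cD .
\end{equation}
To see this, let $S_j$ consist of the sites that can be reached from the inner box through at most $j$ tame sites. For $j\le D/3$, the exterior boundaries of the $S_j$ lie in the annulus, are disjoint, and consist of tame sites. Apply \eqref{green} to each $S_j$.

\subsection{Moves}
Let $1\le\theta\le e^b$. The \emph{move} $(z,\theta)$ resamples the variables in $B_z\setminus\{z\}$, conditioned on $z$ being tunable, and then chooses $\eps_z$ uniformly in $[-c_0/\theta,c_0/\theta]$. Its kernel is at most $C\theta$ times that of plain resampling of $B_z$. A prime denotes the outcome.

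\begin{lemma}\label{lemmove}
Let $z$ be tame in a good configuration. Fix $g$, $y$ and $t\ge\log\cL$, and let $\bar T$ be the center of $T(g,y)$ for $B_z$. Except with probability $e^{-10t}$, a good outcome satisfies
\begin{gather}
|G'(g,y)|\ge e^{-Ct}\max\{|G(g,y)|,\ \theta J_z(g,y)\},\label{movelow}\\
|G'(g,y)|\le\theta e^{Ct-\bar T},\qquad|G'^{(z)}(g,y)|\le e^{Ct-\bar T}.\label{moveup}
\end{gather}
\end{lemma}

\begin{proof}
Let $G^1$ be obtained from the first stage of the move, with $\omega_z$ resampled from $\rho$. The new variables have bounded density with respect to $\P_{B_z}$. All statements below hold except with probability $e^{-11t}$.

By Lemma~\ref{lempoly}, the numerator of $G^1(g,y)$ is at least $e^{-Ct}$ times that of $G(g,y)$. The quotient of the denominators is $\det(1+(V^1-V)G)$ on $B_z$, which is at most $\cL^C$ by tameness and (G3). So $|G^1(g,y)|\ge e^{-Ct}|G(g,y)|$, and likewise for the two factors of $J_z$.

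As a function of $\omega_z$, write $G^1(g,y)=A+B/(\omega_z-a_z)$. Lemma~\ref{lembasic}(1)--(3) and \eqref{center} give
\[
|B|\ge e^{-Ct}J_z(g,y),\qquad e^{-Ct}|G(g,y)|\le|A|+|B|\le e^{Ct-\bar T}.
\]
In the second stage, $|a_z-\hat a_z|\le e^{-cb^2}$. So $e^{-Ct}/\theta\le|\omega_z'-a_z|\le2/\theta$, and Lemma~\ref{lempoly} gives $|A(\omega_z'-a_z)+B|\ge e^{-Ct}\max(|A|/\theta,|B|)$.
\end{proof}

Goodness entered only through the size of $G$ on $B_z\times B_z$ and the bound on $a_z-\hat a_z$. By \eqref{rank} and (G2), the lemma therefore also holds for $G^{(v)}$ if $\|v-z\|\ge b^3$.

\subsection{The amplifier}
A \emph{procedure} is a random sequence of moves, which may abort. Its \emph{density} is the density with respect to $\P$ of the law of its outcome, when the initial configuration has law $\P$. A density has mean at most one.

\begin{proposition}\label{propamp}
There is $\zeta\in(0,\frac12)$ such that, for large $N$ and $h\le K\le b\log\cL$, the following holds with some $\ell\in[b^{6d},\exp(K^{1-\zeta})]$. For all $x,y\in\La_{2N^2}$ with $\ell\le\|x-y\|\le3\ell$ there is a procedure, depending only on the variables in $\La_{\ell^3}(x)$, with these properties.
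\begin{enumerate}
\item It makes at most $K/(\log\cL)^2$ moves. They are in $\La_\ell(x)$, at distance at least $b^3$ from $x$ and $y$.
\item Its density, and that of each initial segment, has $L^{\cL}(\P)$-norm at most $\exp(K^{1-\zeta})$.
\item As long as the configurations are good, it does not abort, it moves only at tame sites, and it multiplies $|G(x,y)|$ by at least $e^{3K}$, except with probability $\cL^{-5}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct procedures with scale $\ell_i$, at most $k_i$ moves, gain $e^{K_i}$, and norm at most $e^{\psi_i}$. All choices are made from the local approximations in (G3) with $r=\ell_i^2$. In good configurations their relative error is negligible, since $T\le Cb\ell_i$ for the pairs involved. A procedure aborts if a required choice is impossible. We use \eqref{movelow} with $t=\log\cL$. Thus a move lowers any prescribed $|G(g,y)|$ by a factor of at most $\cL^C$.

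\emph{Level zero.} Let $\ell_0=b^{6d}$ and $K_0=(\log\cL)^3$. By \eqref{surf} there is a tame $z$ with $\frac13\ell_0<\|z-x\|\le\frac23\ell_0$ and $J_z(x,y)\ge\cL^{-C}|G(x,y)|$. Make the move $(z,\cL^Ce^{K_0})$. We may take $k_0=1$ and $\psi_0=2K_0$.

\emph{Boosts.} Suppose level $i$ is constructed, and write $\ell=\ell_i$. Let $g$ be a source supported far from a site $v$. To \emph{boost} $G(g,v)$, choose the tame $z'$ with $\ell+2<\|z'-v\|\le2\ell+2$ that maximizes $J_{z'}(g,v)=|G(g,z_1')||G(z_2',v)|$. Run the level $i$ procedure for the pair $(z_2',v)$, and then make the move $(z',1)$. The site $z'$ is still tame at that time, by (1).

By \eqref{surf} and \eqref{movelow}, this multiplies $|G(g,v)|$ by at least
\begin{equation}\label{boost}
e^{K_i}\ell^{-C}\cL^{-C(k_i+1)}.
\end{equation}
The kernel of a boost is bounded by a sum of $C\ell^d$ local procedures, each of norm at most $Ce^{\psi_i}$.

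\emph{Level $i+1$.} Fix a large integer $m$. Let $j=e^{\psi_i/2d}$ and $\ell_{i+1}=(2m+3)j$. For $t=1,\dots,m$ in turn, do the following in the annulus $2tj<\|z-x\|\le(2t+1)j$.

Among its tame sites with $\iota_z:=\min(1,J_z(x,y)/|G(x,y)|)\ge1/N$, choose $z$ with probability proportional to $\iota_z$. By \eqref{surf} this probability is at most $C\iota_z/j$, and we abort if that bound fails. Write $J_z(x,y)=|G(x,z_1)||G(z_2,y)|$. Boost $G(x,z_1)$. Then make the move $(z,\theta)$, where $\theta$ is the power of two in $[1/\iota_z,2/\iota_z)$.

By \eqref{movelow} and \eqref{boost} we may take
\[
k_{i+1}=m(k_i+2),\qquad K_{i+1}=m\big(K_i-C(k_i+2)\log\cL-C\log\ell_i\big).
\]

The kernel of stage $t$ is bounded by a sum of fixed local procedures with coefficients $C/(j\theta)$. The sum runs over $z$, $\theta$ and the choices in the boost. The factor $1/\theta$ cancels the cost of the last move. So the density of this sum is $F_t=(C/j)\sum Y$, where each $Y$ has mean at most $1$ and norm at most $Ce^{\psi_i}$. The $Y$ fall into $(\ell\cL)^C$ classes, each consisting of at most $(Cmj)^d$ independent variables.

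For independent $Y\ge0$, Rosenthal's inequality \cite{JSZ} states that
\[
\Big\|\sum Y\Big\|_r\le Cr\Big\{\sum\E Y+\Big(\sum\E Y^r\Big)^{1/r}\Big\}.
\]
With $r=\cL$, the $r$-th root of the number of terms is bounded. Therefore
\[
\|F_t\|_\cL\le(\ell\cL)^Cj^{-1}\big((mj)^d+e^{\psi_i}\big)\le e^{\beta_0\psi_i},\qquad\beta_0=1-\tfrac1{4d},
\]
provided $\log\ell_i\le2\psi_i/m$ and $m$ is large. Under the same condition $j\ge\ell^4$, so different stages involve disjoint sets of variables. The density is thus at most $\prod_tF_t$, a product of independent factors. We may take $\psi_{i+1}=m\beta_0\psi_i$. Initial segments obey the same bound. Also $\log\ell_{i+1}\le\psi_i/d\le2\psi_{i+1}/m$, so the condition propagates.

\emph{Conclusion.} We have $k_i\le5m^i$ and $\psi_i=2K_0(m\beta_0)^i$. For $i\le C\log\cL$ and large $m$,
\[
K_i/m^i\ge K_0-Ci\log\cL-CK_0/m\ge K_0/2 .
\]
Take the first $i$ with $m^iK_0\ge6K$. Then $k_i\le CK/K_0$. Since $K\ge K_0^3$, we also have $\psi_i\le CK\beta_0^i\le K^{1-\zeta}$ for some $\zeta>0$. Each move is tested against $O(i)$ pairs, so \eqref{movelow} is used at most $\cL^3$ times.
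\end{proof}

\subsection{Competing paths are scarce}
Let $\Q$ be a mixture of the laws $\P$ over boundary data, with
\begin{equation}\label{Qhyp}
\text{total mass at most }N^C,\qquad\Q\{|L-v|\le1\}\le C\ \text{ for all }v\in\R .
\end{equation}
By H\"older's inequality, configurations that are not good have negligible mass at every stage of an amplifier started from $\Q$. We discard them throughout.

For an oriented bond $\bz=(z,\hat z)$ in $\La_{N^2}$ and an integer $\tau\in[b,N^{3/2}]$, set
\[
\Phi_\tau(\bz)=|u(z)G(\hat z,0)|\,e^{-|T(\hat z,0)-\tau|/b^4},\qquad\Phi^*_\tau=\max_\bz\Phi_\tau(\bz).
\]
By (G1), (G2), and by \eqref{green} with $S=\{z;\ T(z,0)\le\tau\}$,
\begin{equation}\label{Phi}
|u(z)G(\hat z,0)|\le e^{3b}|u(0)|,\qquad\sum_\bz\Phi_\tau(\bz)\ge c|u(0)| .
\end{equation}
In particular,
\begin{equation}\label{level}
\Phi_\tau(\bz)\ge e^{-b^2}\Phi_\tau^*\quad\Longrightarrow\quad|T(\hat z,0)-\tau|\le b^7 .
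\end{equation}

\begin{proposition}\label{propscarce}
After decreasing $\zeta$, we have for $h\le K\le b\log\cL$ and all $\tau$
\[
\Q\big[\#\{\bz;\ \Phi_\tau(\bz)\ge e^{-K}\Phi^*_\tau\};\ |L|\le b^4\big]\le\exp(K^{1-\zeta}).
\]
\end{proposition}

\begin{proof}
Given a bond $\bz$ that is counted, boost $u(z)=G(f,z)$ using Proposition~\ref{propamp}. By \eqref{change}, $L$ and all the $T(\cdot,0)$ change by $o(b^4)$. By \eqref{boost} and \eqref{movelow}, with probability at least $\frac12$ we have $\Phi'_\tau(\bz)\ge e^K\Phi^*_\tau$.

We claim that the new maximizer $\bz_*$ is then within distance $\ell^2$ of $z$. One of $|u(z_*)|$ and $|G(\hat z_*,0)|$ has at least doubled. Suppose it is the first, and that $\|z_*-z\|>\ell^2$. The resolvent identity and (G2) give
\[
|u'(z_*)|\le C\sum_{v\text{ modified}}|G(z_*,v)||u'(v)|\le e^{-\mu\ell^2/2}|u'(z)| .
\]
By \eqref{level}, both $T'(\hat z,0)$ and $T'(\hat z_*,0)$ are within $2b^7$ of $\tau$. So this contradicts $\Phi'_\tau(\bz_*)\ge\Phi_\tau'(\bz)$. In the second case, the same argument gives $|G'(\hat z_*,0)|\le e^{-\mu\ell^2/2}|G'(\hat z,0)|$, which contradicts \eqref{level}.

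Let $F_\bz$ be the sum of the densities that bound the boost. Let $\mathcal E_\bz$ be the event that $|L|\le2b^4$ and the maximizer is within $\ell^2$ of $z$. The quantity to be estimated is at most $2\sum_\bz\Q[F_\bz;\mathcal E_\bz]$, up to a negligible term. We have $\sum_\bz\Q(\mathcal E_\bz)\le C\ell^{2d}b^4$. H\"older's inequality with exponent $\cL$, applied to the sum and the integral together, gives the bound $\exp(CK^{1-\zeta})$.
\end{proof}

Call a site $v\in\La_{bN}$ \emph{relevant} if $|u(v)G(v,0)|\ge e^{-b\sqrt{\log\cL}}|u(0)|$.

\begin{corollary}\label{correl}
After decreasing $\zeta$, we have for $0\le K\le\cL$
\[
\Q\big[\#\{v\text{ relevant};\ \xi_v\ge K\};\ |L|\le b^3\big]\le Ne^{-K}\exp(\cL^{1-\zeta}).
\]
\end{corollary}

\begin{proof}
Resample $\omega_v$. The event that the old value had $\xi_v\ge K$ has conditional probability at most $Ce^{-K}$. By \eqref{change} and \eqref{Phi}, in the new configuration a bond at $v$ is counted in Proposition~\ref{propscarce}, with $b\log\cL$ in place of $K$, for some $\tau\le Cb^2N$. Sum over $\tau$.
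\end{proof}

\section{Short windows}\label{secshort}

\subsection{Shifting the amplitude at bounded cost}
We keep the setting of Section~\ref{secamp}, and set
\[
X=\cL^{\zeta/4},\qquad M=\cL^{1-\zeta/2},\qquad q=10^{-3}.
\]

\begin{proposition}\label{propshift}
Let $\Q$ satisfy \eqref{Qhyp}, and fix $\delta>0$, $|t_0|\le1$ and $R\ge1$. There is $C_\delta$, independent of $N$ and $R$, such that the following holds for large $N$. Let $\cI\subset[-2X,2X]$ be an interval with $|\cI|\ge1$, and let $\vartheta$ satisfy $\vartheta-\cI\subset[X,3X]$. Then there is a measure on pairs of configurations with common boundary data such that:
\begin{enumerate}
\item Its mass is at least $\Q\{L\in\cI\}-\delta|\cI|$.
\item Both marginals are at most $C_\delta(|\cI|+h)\,\Q$.
\item Each pair has $|L_1-\vartheta|\le2$. On $\La_R$ the two potentials agree, $G_2-G_1=o(1)$, and $u_2-e^{t_0}u_1=o(e^\vartheta)$, uniformly as $N\to\infty$.
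\end{enumerate}
\end{proposition}

\begin{proof}
We attach random marks to a configuration. In Steps 1--4 we discard only events whose mass inside $\{L\in\cI\}$ is $o(1)|\cI|$.

\emph{Step 1: the anchor.} Choose $\tau$ uniformly among the integers in $(N,2N]$. Then choose a bond $\bz=(z,\hat z)$, the anchor, with probability
\[
p_\tau(\bz)=\Phi_\tau(\bz)^q/U_\tau,\qquad U_\tau=\sum_{\bz'}\Phi_\tau(\bz')^q .
\]
By Proposition~\ref{propscarce} and Markov's inequality, we may assume that at most $\exp(2K^{1-\zeta})$ bonds have $\Phi_\tau\ge e^{-K}\Phi^*_\tau$, for each $K=2^ih\le2b$. The bonds with $\Phi_\tau<e^{-h}\Phi_\tau^*$ then carry a fraction $o(1)$ of $U_\tau$, and $\sum\Phi_\tau\le e^h\Phi^*_\tau$. By \eqref{Phi} and \eqref{level} we may assume
\begin{equation}\label{anchor}
|u(z)G(\hat z,0)|\ge e^{-3h}|u(0)|,\qquad|T(\hat z,0)-\tau|\le b^7 .
\end{equation}
By Corollary~\ref{correl} we may also assume that, for all integers $K\le\cL$,
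\begin{equation}\label{few}
\#\{v\text{ relevant};\ \xi_v\ge K\}\le Ne^{-K}\exp(2\cL^{1-\zeta}).
\end{equation}

\emph{Step 2: the resonance.} A \emph{candidate} is a tunable site $v\in\La_{bN}$ with $\|v-z\|\ge N^{1/2d}$ and $M\le\lfloor\xi_v\rfloor\le\cL$. Let $D$ be the numerator of $u(z)$ in Cramer's rule, and let $\partial_v=\partial/\partial\omega_v$. Define the \emph{margin} and the \emph{weight} of a candidate by
\[
m_v=\log\frac{|D-\eps_v\partial_vD|}{|\eps_v\partial_vD|},\qquad
w_v=w(\xi_v,m_v)=e^{(1-1/X)\xi_v}\min\big(1,e^{q(m_v-M)}\big).
\]
Replacing $\eps_v$ by $e^{-t}\eps_v$ adds exactly $t$ to both $\xi_v$ and $m_v$. By \eqref{rank},
\begin{equation}\label{margin}
\frac{u^{(v)}(z)}{u(z)}=\big(1+O(e^{-cb^2})\big)\frac{\eps_v\partial_vD}{D}.
\end{equation}
So a large margin means that $u(z)$ is due almost entirely to the resonance at $v$.

Let $W$ be the total weight of the candidates, and $W_v$ that of the candidates outside $\La_{b^2}(v)$. Set $W_0=Ne^{-5M/X}$. Then $W-W_v\le Cb^{2d}Ne^{-\cL/X}\le W_0$. Choose a candidate $v$ with probability $w_v/(W_0+W_v)$. These probabilities sum to at most one.

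We need to know that the marks do not bias a few variables much. Fix the marks, and consider one of two conditionings:
\begin{itemize}
\item[(a)] all variables outside $B_z$ are fixed;
\item[(b)] all variables except $\omega_v$ are fixed, as well as $\lfloor\xi_v\rfloor$ and the sign of $\eps_v$.
\end{itemize}
Call $Y>0$ \emph{regular} if $Y/\bar Y$ and $\bar Y/Y$ have bounded conditional moments of some order $r\ge2$, for some number $\bar Y$, its center. By Lemma~\ref{lempoly}, $|P|^{\pm q'}$ is regular with $r=500$ when $P$ is affine in each variable and $q'\le q$. Minima of two terms preserve regularity. So do sums with any number of terms, by Jensen's inequality, and the centers add. A product of $k$ factors divides $r$ by $k$.

Hence the probability of the marks, multiplied by $e^{-q\dist(L,\cI)}$, is regular. By the Cauchy--Schwarz inequality and \eqref{Qhyp}:
\begin{itemize}
\item[(F)] An event of conditional probability at most $\eps$, under (a) or under (b), has marked mass at most $C\sqrt\eps\,|\cI|$ inside $\{L\in\cI\}$.
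\end{itemize}
The same holds under (a) when only the anchor is marked.

\emph{Step 3: we may assume $W\ge Ne^{-4M/X}$.} For this step only, make the move $(z,\theta)$ with $\theta=e^{3M}$. By (F), we may assume that $z$ is tame and that $T(f,0)$ is within $h$ of its center for $B_z$. Lemma~\ref{lemmove} and \eqref{anchor} give
\begin{equation}\label{aux}
\theta e^{-Ch}|u(0)|\le|u'(0)|\le\theta e^{Ch}|u(0)|,\qquad|u'^{(z)}(0)|\le e^{Ch}|u(0)| .
\end{equation}
So $z$ belongs to the set $\mathcal Z$ of tunable $v\in\La_{bN}$ with $3M\le\xi'_v\le\cL$ and $|u'^{(v)}(0)|\le e^{-2M}|u'(0)|$. This set is a function of the new configuration alone. Order it by decreasing $T'(\cdot,0)$.

For a given $z$, at most $Cb^7$ values of $\tau$ contribute, so the law of the outcome is at most $\theta\cL^CN^{-1}\Q$. Let $N_1=Ne^{-3M-h}$. The outcomes in which $z$ is among the first $N_1$ elements of $\mathcal Z$ have mass at most $N_1\theta\cL^CN^{-1}=o(1)$.

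Thus we may assume that $N_1/2$ sites $v\in\mathcal Z$ precede $z$ and satisfy $\|v-z\|\ge N^{1/2d}$. In the original configuration these sites are candidates. They are relevant, by \eqref{change}. They satisfy $G^{(v)}(\hat z,0)=(1+o(1))G(\hat z,0)$, by \eqref{rank} and (G2).

For each relevant candidate $v$, apply \eqref{movelow} to $G^{(v)}$ with $t=\cL^{1-\zeta}$. Except with probability $e^{-10t}$,
\[
|u'^{(v)}(0)|\ge e^{-Ct}\theta\,|u^{(v)}(z)G^{(v)}(\hat z,0)| .
\]
By \eqref{few}, the expected number of exceptions with $\xi_v\ge3M$ is $o(N_1)$. For the remaining sites found above, \eqref{anchor} and \eqref{aux} give $|u^{(v)}(z)|\le e^{-2M+Ct}|u(z)|$. Hence $m_v\ge M$, by \eqref{margin}. Their total weight is at least $\frac14N_1e^{3M(1-1/X)}\ge Ne^{-4M/X}$.

\emph{Step 4: the chosen resonance.} By Step 3, a candidate is chosen with probability $1-o(1)$. The candidates with $m_v<-b$ have negligible total weight. The others are relevant, by \eqref{margin}, \eqref{anchor} and (G1). By \eqref{few}, those with $m_v<M/2$ or $\xi_v>\cL/2$ have total weight at most
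\[
CXN\exp(2\cL^{1-\zeta})\big(e^{-qM/2}+e^{-\cL/2X}\big)=o(W).
\]
So we may assume $m_v\ge M/2$ and $\xi_v\le\cL/2$.

Let $\bar u=u-u^{(v)}=u(v)G(v,\cdot)/G(v,v)$ and $\bar L=\log|\bar u(0)|$. By \eqref{margin}, $\bar u(z)=(1+o(1))u(z)$. Together with \eqref{anchor}, (G1) and (G2), this gives
\begin{equation}\label{far}
|G(v,0)|\le e^{Cb}|G(v,z)||G(\hat z,0)|\le\exp(-\tau-cN^{1/2d}).
\end{equation}

By (F) under (a), and Lemma~\ref{lembasic}(2), (3), we may assume $|G(v,0)|\ge e^{-h}|G(v,z)||G(\hat z,0)|$. Then $\bar L\ge L-5h$. By (F) under (b), we may assume $|\bar u|+|u^{(v)}|\le e^h|u|$ on $\La_R$. By \eqref{dec}, we may assume $|u|\le e^h|u(0)|$ on $\La_R$. In particular $|\bar L-L|\le5h$.

\emph{Step 5: sharpening the resonance.} Let $t_1=\lceil\vartheta-\bar L\rceil$ and $t_2=t_1+t_0$. The two configurations of our pair are obtained by replacing $\eps_v$ with $e^{-t}\eps_v$, for $t=t_1$ and $t=t_2$. By \eqref{rank} the new solution is
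\[
u^{(v)}+e^t\big(1+O(e^{-cb^2})\big)\bar u .
\]
Since $t\ge X/2\gg h$, property (3) follows from Step 4, \eqref{far} and (G2).

Under conditioning (b), $t_1$ takes at most three values. For each such $t$ we claim that, outside an event of small conditional probability,
\begin{equation}\label{stable}
p_\tau(\bz)\le C_\delta\,p'_\tau(\bz),\qquad
\widetilde W_t:=\sum_{v'}e^tw(\xi'_{v'}-t,m'_{v'}-t)\le C_\delta(W_0+W_v).
\end{equation}
Here primes refer to the new configuration, and the sum is over its candidates. By (F), choosing $C_\delta$ large makes the discarded mass at most $\frac12\delta|\cI|$.

For the first inequality, \eqref{level} allows us to consider only the bonds $(y,\hat y)$ with $|T(\hat y,0)-\tau|\le2b^7$. By \eqref{far}, for these bonds $G(\hat y,0)$ and $G'(\hat y,0)$ both equal $(1+o(1))G^{(v)}(\hat y,0)$, which does not depend on $\omega_v$. Moreover $|u'(y)|\le2e^t(|u^{(v)}(y)|+|\bar u(y)|)$, and the last bracket is comparable to the center of $|u(y)|$. By regularity, $U'_\tau\le C_\delta e^{qt}U_\tau$. On the other hand $\Phi_\tau'(\bz)=(1+o(1))e^t\Phi_\tau(\bz)$.

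For the second inequality, the terms with $v'\in\La_{b^2}(v)$ sum to at most $W_0$. For the other terms $\xi_{v'}$ is unchanged, and
\[
e^{m_{v'}}=\frac{|c_3+c_2\eps_v|}{|c_1+c_4\eps_v|},\qquad e^{m'_{v'}-t}=\frac{|c_3+c_2e^{-t}\eps_v|}{|c_1e^t+c_4\eps_v|},
\]
with coefficients $c_i$ that do not depend on $\omega_v$. The center of $|c+c'\eps_v|$ is comparable to $|c|+|c'|e^{-\lfloor\xi_v\rfloor}$. So the center of the second quotient is at most a constant times that of the first. Since also $e^te^{-(1-1/X)t}=e^{t/X}\le C$, regularity gives \eqref{stable}.

Finally, fix $t$. The map $\eps_v\mapsto e^{-t}\eps_v$ multiplies the density of $\omega_v$ by at most $Ce^t$, because $v$ is tunable. By \eqref{stable}, the image of the retained marked measure has density, with respect to $\Q$, at most
\[
\frac CN\sum_\tau\sum_\bz C_\delta\,p'_\tau(\bz)\sum_v\frac{C_\delta\,e^tw(\xi'_v-t,m'_v-t)}{\widetilde W_t}\le CC_\delta^2 .
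\]
The integer $t_1$ takes at most $|\cI|+Ch$ values in all, which gives (2).
\end{proof}

\subsection{Limit measures}
We return to $G=G_{\La_{s^4}}$, and fix $\ell$. For each $y$ with $s/2\le\gamma(y)\le2s$, consider the \emph{state} seen from $y$. It consists of the labels $e=y/\gamma(y)$ and $\{\omega_x\}_{x\in\La_\ell}$, and of the fields
\[
\omega_{y+\cdot},\qquad G(y+\cdot,y+\cdot),\qquad u=e^sG(0,y+\cdot).
\]
Let $Q_s$ be $s^{1-d}$ times the sum over $y$ of the laws of these states. Note that $L=\log|u(0)|=s-T(0,y)$.

By \eqref{window}, \eqref{dec} and Lemma~\ref{lembasic}, the $Q_s$ are bounded and tight on each set $\{|L|\le R\}$. So are the laws of $\log|u(x)/u(0)|$, and of the inverse of the restriction of $G$ to a fixed box. Let $Q$ be a limit along a sequence $s\to\infty$, tested against bounded continuous functions supported where $L$ is bounded. It has the following properties.

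\begin{itemize}
\item[(Q1)] $Q\{|L-v|\le1\}\le C$ for all $v$.
\item[(Q2)] $Q$ is invariant under translations of the fields, with the labels kept fixed.
\item[(Q3)] $Q$ is invariant under resampling $\omega$ in a finite set $S$, with $G$ and $u$ updated by the resolvent identity.
\item[(Q4)] Let $a=[U+ke]$, with $U$ independent and uniform in $[-\frac12,\frac12]^d$. For large $k$ and all $v$, the event $\{L\ge v\}\triangle\{\log|u(a)|\ge v-k\}$ has mass at most $Ck^{1-\kappa}$.
\end{itemize}

Properties (Q1) and (Q4) follow from \eqref{count} and \eqref{align}. Property (Q2) follows by relabeling $y$. For (Q3), the exchange of old and new variables is an involution that preserves $Q_s\otimes\P_S$ and is almost everywhere continuous, so it preserves $Q\otimes\P_S$. We use (Q2), and (Q3) in this symmetric form, as the definition of an \emph{invariant} measure.

Let $Q'$ be invariant and satisfy (Q1). In the box $\La$ of Section~\ref{secamp}, each state has the form $G=(H_\La+\Gamma-E)^{-1}$ and $u=Gf$, with boundary data that resampling does not change. So $Q'$ is a mixture of the laws $\P$. Restrict it to those data for which the center of $L$ for $\La$ has modulus at most $|\La|^2$. By \eqref{center}, the result $\Q$ satisfies \eqref{Qhyp}, and it differs negligibly from $Q'$ on $\{|L|\le b^4\}$. Thus Proposition~\ref{propshift} applies.

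\begin{theorem}\label{thmscale}
Every limit $Q$ is invariant under $u\mapsto e^tu$, for all $t\in\R$.
\end{theorem}

\begin{proof}
Let $\mathsf S$ be multiplication of $u$ by $e^{t_0}$, where $|t_0|\le1$. Set $\bar Q=\sum_{k\in\Z}2^{-|k|}\mathsf S^kQ$. This measure also satisfies (Q1)--(Q4).

\emph{Claim: no nonzero invariant $Q'\le\bar Q$ is singular to $\mathsf SQ'$.}

By (Q2) and (Q4), adjacent $L$-windows of length $k$ have $Q'$-masses that differ by $O(k^{1-\kappa})$. Summing over dyadic scales, we find $\varrho\ge0$ such that, for dyadic $X$ and $|i|\le4$,
\begin{equation}\label{dens}
Q'\{iX\le L<(i+1)X\}=\varrho X+O(X^{1-\kappa}).
\end{equation}
For each such $X$ choose the corresponding $N$. Then $h\le C(\log X)^{10}$.

Take a fixed bounded $\cI$ of positive mass, and a small $\delta$. Proposition~\ref{propshift} gives $Q'\{|L-\vartheta|\le2\}\ge c/h$ for all $\vartheta\in[\frac32X,\frac52X]$. So $Q'\{0\le L<4X\}\ge cX/h$, and \eqref{dens} forces $\varrho>0$.

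Suppose now that $Q'\perp\mathsf SQ'$, and let $\eps>0$. There is a uniformly continuous function $0\le\varphi\le1$ of the labels and of the fields in some box $\La_R$ such that
\[
Q'\big[(1-\varphi)+\varphi\circ\mathsf S;\ |L|\le4\big]\le\eps .
\]
Apply Proposition~\ref{propshift} with $\cI=[-2X,-X]$, $\vartheta=0$ and $\delta=\varrho/4$. The pairs $(\mathbf q_1,\mathbf q_2)$ have mass at least $\varrho X/2$. Their marginals are at most $2C_\delta XQ'$. They satisfy $(1-\varphi(\mathbf q_2))+\varphi(\mathsf S\mathbf q_1)=1-o(1)$. Integrating gives $\varrho\le CC_\delta\eps$, which is false for small $\eps$. This proves the claim.

Let $r=d(\mathsf S\bar Q)/d\bar Q\in[\frac12,2]$. It is an invariant function, being the quotient of two invariant measures. Let $A=\{r\le c\}$ for some $c$. Each of $A\setminus\mathsf SA$ and $\mathsf SA\setminus A$ is invariant and is disjoint from its image under $\mathsf S$. By the claim, both are null.

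Thus $r\circ\mathsf S=r$, and $\mathsf S^k\bar Q=r^k\bar Q$ for all $k\in\Z$. By (Q1), $r=1$. Finally, $3Q=5\bar Q-2\mathsf S\bar Q-2\mathsf S^{-1}\bar Q=\bar Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmren}]
By Theorem~\ref{thmscale}, the law of $L$ under any limit $Q$ is a multiple of Lebesgue measure. By \eqref{count}, the multiple is $d|\B|$.
\end{proof}

\section{Mott's formula}\label{secMott}

Let $s=\log\frac1\nu$, $\Theta=\La_{s^4}$ and $G=G_\Theta$. We set
\[
F(x)=x^2\sqrt{(1-x^2)_+},\qquad Z_x=\log\|G\delta_x\|\ge-C .
\]

\subsection{Reduction to two sites}
Let $D_{jk}(x,y)=\phi_j(x)\phi_k(y)-\phi_j(y)\phi_k(x)$ and $X_{jk}=\langle\phi_j,X_1\phi_k\rangle$. For $j\ne k$ we have $\frac12\sum_{x,y}D_{jk}(x,y)^2=1$. So translation invariance turns \eqref{kubo} into
\begin{equation}\label{Xi}
\Sigma_E([0,\nu])=\frac\pi2\sum_{y\ne0}\E\,\Xi_y,\qquad
\Xi_y=\sum_{\lambda_j\le E<\lambda_k\le\lambda_j+\nu}(\lambda_k-\lambda_j)X_{jk}^2D_{jk}(0,y)^2 .
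\end{equation}

For $0<\|y\|\le s^2$, let $\Theta'=\Theta\setminus\{0,y\}$. Let $u,w\in\ell^2(\Theta)$ be annihilated by $H_\Theta-E$ on $\Theta'$, with values $(1,0)$ and $(0,1)$ at $(0,y)$. On $\{0,y\}$,
\[
(H_\Theta-E)(u,w)=K=\begin{pmatrix}\omega_0-a&-t\\-t&\omega_y-a'\end{pmatrix},\quad\text{so}\quad(u,w)=(G\delta_0,G\delta_y)K .
\]
Let $\hat u,\hat w$ be the normalized vectors, and set
\[
\tau=\frac t{\|u\|\|w\|},\qquad\mathcal X=\langle\hat w,X_1\hat w\rangle-\langle\hat u,X_1\hat u\rangle .
\]
None of $u,w,a,a',\tau,\mathcal X$ depends on $\omega_0$ or $\omega_y$.

\begin{lemma}\label{lemtwo}
We have
\[
\Sigma_E([0,\nu])=\frac{\pi\nu^3}4\sum_{0<\|y\|\le s^2}\E\big[\tilde\rho\,\mathcal X^2F(2|\tau|/\nu)\big]+O(\nu^{3+c}),
\]
where $\tilde\rho$ is an average of $\rho(v)\rho(v')$ over $|v-a|,|v'-a'|\le\nu^{1/2}$.
\end{lemma}

\begin{proof}
\emph{Preliminary reductions.} We have $\Xi_y\le C(\sum_z|z_1|\mathsf Q(0,z)\mathsf Q(z,y))^2$, so $\E\,\Xi_y^2\le Ce^{-c\|y\|}$ by \eqref{corr}. We may therefore restrict to $\|y\|\le s^2$, and to an event of probability $1-Ce^{-cs^2}$ on which:
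\begin{itemize}
\item $\mathsf Q(x,z)\le e^{-c\|x-z\|}$ for $x\in\La_{3s^2}$ and $\|x-z\|\ge s^2$;
\item $|G(x,z)|\le e^{-cs^2}$ for $x\in\La_{s^2}$ and $z\notin\La_{2s^2}$.
\end{itemize}
Let $\delta=\frac1{100}$. Let $\mathcal J$ be the set of $j$ with $|\lambda_j-E|\le\nu^{1-2\delta}$ and $\max_{\La_{3s^2}}|\phi_j|\ge\nu^{10}$. These eigenfunctions are concentrated in $\La_{4s^2}$, up to $e^{-cs^2}$. Pairs not contained in $\mathcal J$ contribute $O(\nu^{10})$ to $\Xi_y$, because $\sum_k\phi_k(x)^2\|X_1\phi_k\|^2\le s^C$ for $x=0,y$.

Consider the event
\[
\mathcal G=\Big\{\|G_{\Theta'}\|\le\nu^{-\delta},\ \sum_z|u(z)w(z)|\le\nu^{-\delta}|t|\Big\}.
\]
It does not depend on $\omega_0$ or $\omega_y$. Lemma~\ref{lembasic}(1), (2), applied to $G_{\Theta'}$, gives $\P(\mathcal G^c)\le s^C\nu^\delta$.

Minami's lemma \cite{Mi,GV} states that the determinant of the restriction of $\operatorname{Im}(H-E-i\nu)^{-1}$ to $\{0,y\}$ has $\E_{\{0,y\}}$-mean at most $\pi^2\|\rho\|_\infty^2$. The sum of $D_{jk}(0,y)^2$ over eigenvalues within $\nu$ of $E$ is at most $8\nu^2$ times this determinant. So $\mathcal G^c$ contributes at most $s^C\nu^{3+\delta}$. From now on we work on $\mathcal G$, where $1\le\|u\|,\|w\|\le C\nu^{-\delta}$.

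\emph{The two-level system.} Let
\[
\mathsf M=\begin{pmatrix}\epsilon_1&-\tau\\-\tau&\epsilon_2\end{pmatrix},\qquad\epsilon_1=\frac{\omega_0-a}{\|u\|^2},\quad\epsilon_2=\frac{\omega_y-a'}{\|w\|^2}.
\]
For $j\in\mathcal J$ set $c_j=(\|u\|\phi_j(0),\|w\|\phi_j(y))^T$. Solving the eigenvalue equation on $\Theta'$, and pairing it with $\hat u$ and $\hat w$, gives
\begin{equation}\label{twolevel}
\phi_j=(\hat u,\hat w)c_j+O(\nu^{1-3\delta}),\qquad\mathsf Mc_j=(\lambda_j-E)(\hat u,\hat w)^T\phi_j+O(\nu^9).
\end{equation}
In particular $|\mathcal J|\le2$.

Suppose $\mathcal J=\{j,k\}$. Then $\|(c_j,c_k)^{-1}\|\le2$, so $\|\mathsf M\|\le C\nu^{1-2\delta}$. The definition of $\mathcal G$ now gives $\sum|\hat u\hat w|\le C\nu^{1-3\delta}$. Hence $(c_j,c_k)$ is within $O(\nu^{1-3\delta})$ of an orthogonal matrix. That matrix transforms $\mathsf M$ into $\operatorname{diag}(\lambda_j-E,\lambda_k-E)+O(\nu^{2-5\delta})$. Computing the commutator of $\mathsf M$ with the matrix of $X_1$ in both bases, we obtain
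\begin{equation}\label{dipole}
|(\lambda_k-\lambda_j)X_{jk}|=|\tau\mathcal X|+O(\nu^{2-6\delta}),\qquad D_{jk}(0,y)^2=\frac{1+O(\nu^{1-3\delta})}{\|u\|^2\|w\|^2}.
\end{equation}

Conversely, if $\|\mathsf M\|\le2\nu$, then $|\mathcal J|=2$. Indeed, $\hat u$ and $\hat w$ are then almost orthonormal and are concentrated in $\La_{2s^2}$, and $H-E$ maps them to vectors of norm $O(\nu^{1-\delta})$. For $x\in\La_{2s^2}$, the eigenfunctions with $\max_{\La_{3s^2}}|\phi_j|<\nu^{10}$ satisfy
\[
\sum_j\phi_j(x)^2=\sum_j\sum_z\phi_j(x)^2\phi_j(z)^2\le s^C\nu^{20}.
\]
So $\hat u$ and $\hat w$ are within $o(1)$ of the span of $\{\phi_j\}_{j\in\mathcal J}$.

\emph{Integration.} The eigenvalues of $\mathsf M$ are $m\pm g/2$, where $m=\frac12(\epsilon_1+\epsilon_2)$ and $g^2=(\epsilon_1-\epsilon_2)^2+4\tau^2$. We compare $\|u\|^2\|w\|^2\Xi_y$ with
\[
\tau^2\mathcal X^2g^{-1}\,1\{2|m|<g<\nu\}.
\]
Up to $O(\nu^9)$, both vanish unless $\|\mathsf M\|\le2\nu$, and both are at most $s^C(g+\nu^{3/2})$. By \eqref{dipole} they differ by at most $s^C\nu^{5/4}$, except where $m\pm g/2$ or $g-\nu$ is within $\nu^{3/2}$ of zero. That exceptional set has area $O(\nu^{9/4})$ in the $(\epsilon_1,\epsilon_2)$-plane.

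Since $d\omega_0d\omega_y=\|u\|^2\|w\|^2d\epsilon_1d\epsilon_2$, the integrated error is at most $s^C\nu^{13/4}$. The integral of the main term is
\[
2\mathcal X^2\tau^2\sqrt{(\nu^2-4\tau^2)_+}=\tfrac12\nu^3\mathcal X^2F(2|\tau|/\nu).
\]
On its support $|\omega_0-a|,|\omega_y-a'|\le\nu^{1/2}$. Insert this in \eqref{Xi}, taking $\tilde\rho=\rho(a)\rho(a')$ off $\mathcal G$.
\end{proof}

\subsection{Evaluation of the sum}

\begin{proof}[Proof of Theorem~\ref{thmMott}]
The terms in Lemma~\ref{lemtwo} are bounded by a power of $s$, so we may discard events of probability $Ce^{-s^c}$. We assume \eqref{global} and $\|G\|,\|G_{\Theta'}\|\le e^{\sqrt s}$. For $x=0,y$ we also assume that $|G(x,x)|\ge e^{-\sqrt s}$, and that $|G(x,z)|\le e^{-s^c}$ when $\|z-x\|>s^{1/8d}$.

Since $t=G(0,y)\det K$, we have $\log|\tau|=-T(0,y)+O(\sqrt s)$. So only the $y$ with $s/2\le\gamma(y)\le2s$ matter. For these, the restriction of $G$ to $\{0,y\}$ is diagonal up to $e^{-s/3}$. Therefore
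\begin{gather*}
|a-a_0|+|a'-a_y|\le e^{-s/4},\qquad\mathcal X=y_1+O(\sqrt s),\\
|\tau|=e^{-T(0,y)-Z_0-Z_y}\big(1+O(e^{-s/4})\big).
\end{gather*}
Let $F_y=F(2e^{s-T(0,y)-Z_0-Z_y})$. We show below that $\sum_y\E F_y\le Cs^{d-1}$. Using \eqref{anti} and the H\"older continuity of $F$, we get
\begin{equation}\label{Msum}
\frac{\bar\sigma_E(\nu)}{\nu^2s^{d+1}}=\frac\pi4\,s^{1-d}\sum_y\frac{y_1^2}{\gamma(y)^2}\,\E\big[\rho(a_0)\rho(a_y)F_y\big]+o(1).
\end{equation}

\emph{Localizing the end factors.} Let $Z^\ell_x=\log\|G_{\La_\ell(x)}\delta_x\|$ and $W_x=\rho(a_x^\ell)1\{Z_x^\ell\le\ell\}$. For $r\le s^{1/8d}$, let $\mathcal B_r$ be the event that
\[
|G(x,z)-G_{\La_r(x)}(x,z)|>e^{-\mu r}\quad\text{or}\quad|G(x,z)|>e^{r/2}
\]
for some $x\in\{0,y\}$ and $z\in\La_{r+1}(x)$. With $S=\La_{r+1}(0)\cup\La_{r+1}(y)$ we have $\P_S(\mathcal B_r)\le Ce^{-cr}$.

Let $r^*$ be the largest $r$ for which $\mathcal B_r$ occurs, or $1$ if there is none. Then $|Z_0|+|Z_y|\le Cr^*$, so $F_y\le Ce^{-|T(0,y)-s|/r^*}$. By \eqref{dec} and \eqref{window},
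\[
\sum_y\E[F_y;\ r^*=r]\le Ce^{-cr}s^{d-1}.
\]
This proves the bound used in \eqref{Msum}.

If $r^*<\ell$ and $\ell$ is large, then $Z_x=Z_x^\ell+O(e^{-c\ell})$ and $Z_x^\ell\le\ell$. By \eqref{aloc}, \eqref{dec} and \eqref{window}, we may therefore replace $\rho(a_x)$ by $W_x$ and $Z_x$ by $Z^\ell_x$ in \eqref{Msum}, with error $O(e^{-c\ell})$.

\emph{Passing to the limit.} Take a sequence along which $Q_s\to Q$. The localized integrand is bounded by $C_\ell e^{-|L|}$. It is continuous $Q$-almost everywhere, because \eqref{dec} shows that the variables near the two ends have an absolutely continuous law under $Q$. So the localized sum, with its factor $s^{1-d}$, converges to
\[
\int e_1^2\,W_0W_y\,F\big(2e^{L-Z_0^\ell-Z_y^\ell}\big)\,dQ .
\]
By Theorem~\ref{thmscale} and $\int_\R F(2e^t)\,dt=\frac13$, for every $k>0$ this equals
\begin{equation}\label{last}
\frac1{3k}\int e_1^2\,W_0W_y\,1\{-k\le L<0\}\,dQ .
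\end{equation}

We evaluate \eqref{last} for large $k$, by returning to finite $s$. Replace $T(0,y)$ by its center $\bar T$ for $S=\La_\ell(0)\cup\La_\ell(y)$. The indicator changes only if $T(0,y)$ is within $|T(0,y)-\bar T|$ of an endpoint. By \eqref{center}, \eqref{dec} and \eqref{window}, the integral changes by $O_\ell(1)$. The variables $W_0$, $W_y$ and $\bar T$ are independent. So, up to $O_\ell(1)$, the integral is
\[
(\E W_0)^2\lim_s s^{1-d}\,\E\int_{\cT_{s+k}\setminus\cT_s}\frac{x_1^2}{\gamma(x)^2}\,dx .
\]
The integrand is homogeneous of degree zero. By \eqref{align} and \eqref{global}, the last limit is
\[
kd\int_\B\frac{x_1^2}{\gamma(x)^2}\,dx+O(k^{1-\kappa})=k(d+2)\int_\B x_1^2\,dx+O(k^{1-\kappa}).
\]
Letting $k\to\infty$, we find that \eqref{last} equals $\frac{d+2}3(\E W_0)^2\int_\B x_1^2\,dx$, whatever the sequence. Finally, $\E W_0\to n(E)$ as $\ell\to\infty$, by Lemma~\ref{lemself}. The theorem now follows from \eqref{Msum}.
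\end{proof}

\end{document}
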